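\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\ra}{\rightarrow}

\title[Decompositions of the diagonal in small index]{Decompositions of the diagonal for hypersurfaces of small index}
\author{Claude}
\date{Autonomous unpublished manuscript}

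\begin{document}

\begin{abstract}
A smooth hypersurface of degree $d$ in $\PP^n$ can have an integral decomposition of the diagonal only if $n\geq d$. Fiammengo and L\"uders gave examples for $d$ prime and $n\geq 2d-3$, and pointed out the problem of finding examples of small index. We solve this problem in positive characteristic, in the optimal range: if a power of the characteristic $p$ is congruent to $-1$ modulo $d$, the Fermat hypersurface has a decomposition of the diagonal if and only if $n\geq d$. This includes hypersurfaces of index one in every dimension, such as the Fermat quartic threefold for $p\equiv 3 \bmod 4$. For $p\equiv -1\bmod d$ we compute the torsion order of all Fermat hypersurfaces of dimension at least two, and we prove, in these characteristics, a conjecture of Fiammengo and L\"uders on quotients of their products. Over the complex numbers we construct a smooth quartic fourfold with a decomposition of the diagonal.
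\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the following question: for which $d$ and $n$ is there a smooth hypersurface of degree $d$ in $\PP^n$ with an integral decomposition of the diagonal? A stably rational variety has such a decomposition, and most proofs of stable irrationality proceed by excluding it. A necessary condition is that the index $n+1-d$ be positive.

For very general hypersurfaces of degree at least 4 the answer is negative. After work by many authors, among them Totaro \cite{T}, who treated quartic fourfolds, this was proved in every dimension by Hotchkiss \cite{H} for $d\geq 5$, and by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} for $d=4$.

Much less is known about special hypersurfaces. Voisin \cite{V} and Colliot-Th\'el\`ene \cite{CT2} found cubics with a decomposition of the diagonal, the latter in every dimension at least 2. Recently Fiammengo and L\"uders proved that the Fermat hypersurface
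$$F_n:=\{x_0^d+\dots+x_n^d=0\}\subset\PP^n$$
has one if $d$ is a prime different from the characteristic and $n\geq 2d-3$, see \cite[Theorem 1.7]{FL}. So the degree of their examples is at most about half the dimension, and in \cite[Section 8]{FL} they single out the existence of examples of small index as a difficult problem. As far as we know, no example of index one and degree at least 4 was available over any field.

We obtain examples for all $3\leq d\leq n$, in infinitely many characteristics for each $d$. To state the result, let $X$ be a smooth projective variety over an algebraically closed field $k$. For a field $K\supset k$ let $A_0(X_K)\subset \CH_0(X_K)$ be the group of classes of degree 0. The {\it torsion order} $\Tor(X)$ is the least positive integer which kills $A_0(X_K)$ for every $K$, or $\infty$ if there is none. Then $X$ has a decomposition of the diagonal if and only if $\Tor(X)=1$.

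\medskip

{\bf Main Theorem }{\it Let $d,n\geq 3$, and let $k$ be an algebraically closed field of characteristic $p>0$ such that $p^\nu\equiv -1\bmod d$ for some $\nu\geq 1$.
\begin{enumerate}
\item The Fermat hypersurface $F_n$ has a decomposition of the diagonal if and only if $n\geq d$.
\item The torsion order of any smooth hypersurface
\begin{equation}\label{eq: X}x_0^d+x_1^d+x_2^d+x_3^d+g(x_4,\dots,x_n)=0\end{equation}
is a power of $p$. It is $1$ if $n\geq d$ and $p>d$.
\item If $p\equiv -1\bmod d$ and $n<d$, then $\Tor(F_n)=p$.
\end{enumerate}
Moreover, over $\mathbb{C}$, and over any algebraically closed field of characteristic different from $2$ and $3$, for every $n\geq 5$ there is a smooth quartic in $\PP^n$ with a decomposition of the diagonal.}

\medskip

The form $g$ in (2) is an arbitrary nonsingular form of degree $d$, so the examples have many moduli when $n$ is large. In characteristic 0 we do not reach index one: in particular the case of complex quartic threefolds remains open.

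As in \cite{CT2} and \cite{FL}, we prove that a torsion order is 1 by giving two coprime bounds for it. For $n\geq d$, the method of Inose and Mizukami \cite{IM}, applied to torsion orders in \cite{FL}, shows that $\Tor(F_n)$ divides a power of $d$. The main point is to remove the primes dividing $d$. For this we replace an affine hypersurface $h=0$ by the Artin--Schreier variety $z^p-z=th$, as one does when counting points with exponential sums. For the equation \eqref{eq: X} this variety is fibered in quotients of $C_t^4$, where $C_t$ is the curve $z^p-z=tx^d$. We show that the relevant part of the motive of $C_t^2$ is divisible by the Lefschetz motive after inverting only $p$. Then the relevant part of the motive of $C_t^4$ is divisible by its square, and this suffices. With coefficients in a field of characteristic 0, the motives of Artin--Schreier curves and of Fermat varieties are studied in \cite{OY}.

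Section \ref{sec: prel} contains the tools and the definition of the curves $C_t$. Section \ref{sec: surface} is devoted to the surface $C_t^2$, whose zero-cycles are controlled by the Merkurjev--Suslin theorem. In Section \ref{sec: fourfold} we pass to $C_t^4$ and prove (1) and (2). In Section \ref{sec: quotients} we prove \cite[Conjecture 1.8]{FL} in characteristic $p\equiv-1\bmod d$ and deduce (3). The quartics are constructed in Section \ref{sec: quartics}.

\section{Preliminaries: the torsion order and the curves $C_t$}\label{sec: prel}

Throughout the paper $k$ is an algebraically closed field and $K$ is a field containing $k$. From Section \ref{subsec: T} to the end of Section \ref{sec: quotients}, $k$ has characteristic $p>0$, $d\geq 3$, and $q$ is a power of $p$ such that $q+1=dm$ for an integer $m$.

\subsection{The torsion order}
Let $X$ be a smooth projective variety over $k$, let $o\in X(k)$, and let $\delta\in X(k(X))$ be the generic point. Then $\Tor(X)$ is the order of $\delta-o$ in $A_0(X_{k(X)})$, see \cite{CL}. So $\Tor(X)$ divides a power of $N$ if and only if $A_0(X_K)[1/N]=0$ for every $K$. We will use three known results.
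\begin{itemize}
\item[(T1)] If $\Tor(X)$ is finite and invertible in $k$, then $H^i(X,\OO_X)=0$ for $i>0$. This follows from the action of correspondences constructed in \cite{CR}; cf.\ \cite[Lemma 2.2]{T}.
\item[(T2)] If $X\subset\PP^n$ is a smooth hypersurface of degree $d\leq n$, then $\Tor(X)$ divides $d!$ (Roitman, see \cite[Proposition 5.2]{CL}).
\item[(T3)] If $X$ is a surface and $\Tor(X)$ is finite, then $\Tor(X)$ is the exponent of the torsion subgroup of $\NS(X)$, up to a power of the exponential characteristic (Kahn, \cite{K}).
\end{itemize}

\subsection{Quotients by finite groups}
For a finite group $G$ we put $N_G:=\sum_{g\in G}g$.

\begin{lemma}\label{lemma: quotient}
Let $X$ and $X'$ be smooth projective varieties, and let $G$ be a finite group acting faithfully on $X$, with $k(X')=k(X)^G$. There are homomorphisms $\pi_*:A_0(X_K)\ra A_0(X'_K)$ and $\pi^*:A_0(X'_K)\ra A_0(X_K)$ such that $\pi^*\pi_*=N_G$ and $\pi_*\pi^*=|G|$.
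\end{lemma}
\begin{proof}
They are induced by the closure of the graph of $X\dashrightarrow X'$. There are dense open subsets $U\subset X$ and $U'\subset X'$ such that $U\ra U'$ is a $G$-torsor. The identities hold for zero-cycles supported on $U_K$ and $U'_K$, and by the moving lemma these represent all classes.
\end{proof}

The next lemma is a form of the criterion of Inose and Mizukami, cf.\ \cite{IM} and \cite[Section 5]{FL}.

\begin{lemma}\label{lemma: IM}
Let a finite group $G$ act on a smooth projective variety $X$, and let $\ell\nmid|G|$ be a prime. Assume that each irreducible representation of $G$ over $\overline{\F}_\ell$ has a nonzero vector fixed by a subgroup $H$ which acts faithfully on $X$ with rational quotient. Then $A_0(X_K)\otimes\Z_{(\ell)}=0$.
\end{lemma}
\begin{proof}
The annihilator $\mathfrak{a}\subset\Z_{(\ell)}[G]$ of $A_0(X_K)\otimes\Z_{(\ell)}$ is a two-sided ideal. By Lemma \ref{lemma: quotient}, with $X'$ a projective space, it contains $N_H$ for every $H$ as in the statement. If $1\notin\mathfrak{a}$, the ring $(\Z_{(\ell)}[G]/\mathfrak{a})\otimes\overline{\F}_\ell$ is nonzero by Nakayama's lemma. A simple module over it is an irreducible representation killed by all these $N_H$. This is impossible, because $N_H$ multiplies an $H$-fixed vector by the unit $|H|$.
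\end{proof}

\begin{lemma}\label{lemma: rational}
Let $X$ be the affine hypersurface defined by an irreducible polynomial $A(x,w)+A'(w)$. Assume that $A$ and $A'$ are nonzero, and that $A$ is homogeneous in $x=(x_1,\dots,x_r)$ of degree $a$, with $a$ invertible in $k$. Let $\mu_a$ act by scaling $x$. Then the action is faithful and $X/\mu_a$ is rational.
\end{lemma}
\begin{proof}
The functions $x_1$ and $A$ are nonzero on $X$. Put $\xi_i:=x_i/x_1$ for $i\geq 2$. We have $x_1^a=-A'(w)/A(1,\xi,w)$, so $k(X)$ has degree at most $a$ over $k(\xi,w)$. Since $\mu_a$ acts faithfully and fixes $\xi$ and $w$, the field of invariants is $k(\xi,w)$. It is generated by $\dim X$ elements.
\end{proof}

\begin{proposition}\label{prop: power of d}
If $d$ is invertible in $k$ and $n\geq d$, then $\Tor(F_n)$ divides a power of $d$.
\end{proposition}
\begin{proof}
Let $G=\mu_d^n$ act on the chart $x_0=1$, and let $\ell\nmid d$. An irreducible representation is a character $(a_1,\dots,a_n)\in(\Z/d\Z)^n$. Two of the $n+1$ sums $a_1+\dots+a_j$, $0\leq j\leq n$, coincide. Hence $\sum_{i\in I}a_i=0$ for a nonempty set $I$. The character is trivial on the subgroup $\mu_d$ which scales the $x_i$, $i\in I$, simultaneously. Lemmas \ref{lemma: rational} and \ref{lemma: IM} give the statement.
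\end{proof}

\subsection{The groups $T_j(U,f)$}\label{subsec: T}
We put $R:=\Z[1/p]$, and a subscript $R$ denotes the tensor product with $R$.

\begin{definition}
Let $U$ be a quasi-projective $K$-scheme and $f\in\OO(U)$. Let $U_f\subset U\times\A^1$ be the \'etale cover $z^p-z=f$. For $a\in\F_p$ let $\tau_a$ be its automorphism $z\mapsto z+a$. We put
$$\epsilon:=1-\frac1p\sum_{a\in\F_p}\tau_a,\qquad T_j(U,f):=\epsilon\CH_j(U_f)_R.$$
\end{definition}

\begin{lemma}\label{lemma: T}
\begin{enumerate}
\item Adding to $f$ a function $h^p-h$ does not change $T_j(U,f)$.
\item If $K'/K$ is purely inseparable, or of degree $p$, then $T_j(U,f)\ra T_j(U_{K'},f)$ is injective.
\item Let $\pi:U\ra V$ be a morphism of quasi-projective $K$-schemes. If $T_i(U_v,f)=0$ for all $i\leq j$ and all scheme points $v\in V$, then $T_j(U,f)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) replace $z$ by $z+h$. For (2) one reduces to a finite extension, where pullback followed by pushforward is multiplication by a power of $p$. For (3) we use noetherian induction on $V$, which we can assume integral, with generic point $\eta$. The direct limit of the groups $T_j(\pi^{-1}(V'),f)$ over the dense open subsets $V'$ is $T_{j-\dim V}(U_\eta,f)=0$. By the localization sequence, every class comes from the preimage of a proper closed subset of $V$, so it is zero.
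\end{proof}

\begin{proposition}\label{prop: exponential}
Let $Y=\{h=0\}\subset\A^N_K$, and let $t$ be a further coordinate. If $T_1(\A^N\times\A^1,th)=0$, then $\CH_0(Y)_R=0$.
\end{proposition}
\begin{proof}
Let $Z$ be the variety $z^p-z=th$. Its closed subscheme $Z'=\{h=0\}$ consists of $p$ copies of $Y\times\A^1_t$, permuted by $\F_p$. So $\epsilon\CH_1(Z')_R\simeq\CH_0(Y)_R^{\oplus(p-1)}$. The complement $Z''$ is $(\A^N\setminus Y)\times\A^1_z$, with $\F_p$ acting by translations on the last factor. We use localization and homotopy invariance for higher Chow groups \cite{B1,B2}. The former gives an equivariant exact sequence
$$\CH_1(Z'',1)\ra\CH_1(Z')\ra\CH_1(Z),$$
and by the latter $\F_p$ acts trivially on the first term. Hence $\epsilon\CH_1(Z')_R$ injects into $\epsilon\CH_1(Z)_R=0$.
\end{proof}

\subsection{The curves $C_t$ and their products}
\begin{definition}
For $t\in K^*$, let $C_t$ be the smooth projective model of the affine curve $z^p-z=tx^d$. Let $G_r\subset\F_p^r$ be the subgroup of the vectors with sum 0, acting on $C_t^r$ by the translations $\tau_a$, and put
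$$e_r:=\frac{1}{p^{r-1}}N_{G_r}-\frac1{p^r}N_{\F_p^r}.$$
\end{definition}

The curve $C_t$ has one point at infinity, which is $K$-rational. The group $\mu_d$ acts on it by scaling $x$, and commutes with $\F_p$. Over $K(t^{1/d})$ it becomes isomorphic to the curve $C_1$, which is defined over $k$.

The element $e_r$ is an idempotent. After adjoining $p$-th roots of unity, it is the sum of the projectors for the characters $(\psi,\dots,\psi)$ of $\F_p^r$, with $\psi\neq1$. So it kills everything which is fixed by one of the factors $\F_p$, and
\begin{equation}\label{eq: e4}e_4=e_4\circ(e_2\times e_2).\end{equation}

\begin{proposition}\label{prop: product}
We have $T_j\left(\A^r_K,t(x_1^d+\dots+x_r^d)\right)\simeq e_r\CH_j(C_t^r)_R$.
\end{proposition}
\begin{proof}
Let $C'=C_t\setminus\{\infty\}$. The functions $x_1,\dots,x_r$ and $z:=z_1+\dots+z_r$ exhibit $(C')^r$ as a $G_r$-torsor over the variety $z^p-z=t\sum x_i^d$. Since $|G_r|$ is invertible in $R$, the left hand side is $e_r\CH_j((C')^r)_R$. Each component of $C_t^r\setminus(C')^r$ is fixed pointwise by one factor $\F_p$, so $e_r$ kills the cycles supported on it.
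\end{proof}

\section{The surface $C_t\times C_t$}\label{sec: surface}

In this section $S:=C_t\times C_t$ and $e:=e_2$. A bar denotes base change to an algebraic closure of $K$. Our goal is the following statement.

\begin{theorem}\label{theorem: surface}
For every field $K\supset k$ and every $t\in K^*$ we have $e\CH_0(S)_R=0$.
\end{theorem}

We first bound the exponent of this group, then we determine the Galois action on the cohomology of $S$, and finally we show that there is no torsion.

\subsection{A bound for the exponent}

Any two nondegenerate Hermitian forms of the same rank over $\F_{q^2}$ are equivalent. So there is a linear change of coordinates over $k$ such that
\begin{equation}\label{eq: hermitian}x_1^{q+1}+x_2^{q+1}=u^qv+uv^q.\end{equation}

\begin{lemma}\label{lemma: m2}
The group $e\CH_0(S)_R$ is killed by $m^2$.
\end{lemma}
\begin{proof}
We claim that $T_0(\A^2_K,t(u^qv+uv^q))=0$. By Lemma \ref{lemma: T}, applied to the projection to the $u$-line, it is enough to consider $T_0(\A^1,av+bv^q)$ over a perfect field. There $bv^q$ and $b^{1/q}v$ differ by a function $h^p-h$. So the cover is $z^p-z=\lambda v$ for a constant $\lambda$. This is an affine line or a disjoint union of affine lines, and its group $\CH_0$ is zero.

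The map $(x_1,x_2,z)\mapsto(x_1^m,x_2^m,z)$ is an $\F_p$-equivariant finite flat morphism of degree $m^2$ from $z^p-z=t(x_1^{q+1}+x_2^{q+1})$ to $z^p-z=t(x_1^d+x_2^d)$. The lemma follows from the claim, \eqref{eq: hermitian} and Proposition \ref{prop: product}.
\end{proof}

The following is the argument of Bloch and Srinivas \cite{BS}.

\begin{lemma}\label{lemma: BS}
Let $K$ be perfect, and assume that the positive integer $N$ kills $e\CH_0(S_{K(S)})_R$. There are a smooth projective curve $D$, possibly disconnected, a morphism $\iota:D\ra S$ and a class $\gamma\in\CH_2(D\times S)_R$ such that $Ne=(\iota\times\mathrm{id})_*\gamma$ in $\CH_2(S\times S)_R$. So $Ne$ acts as $\gamma_*\circ\iota^*$.
\end{lemma}
\begin{proof}
The restriction of the correspondence $Ne$ to the generic fiber of the first projection is $Ne(\delta)=0$. Hence $Ne$ is represented by a cycle whose components $Z$ do not dominate the first factor. If $Z$ projects onto a curve, it lifts birationally to the product of the normalization of this curve with $S$. If $Z$ projects onto a closed point, we use the normalization of a curve which contains this point and is regular there. Let $D$ be the disjoint union of these normal curves. It is smooth because $K$ is perfect.
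\end{proof}

\subsection{The Galois action on the cohomology}
Let $K$ be perfect and let $\ell\neq p$ be a prime. We put
$$L:=K(t^{1/d}),\quad \Gamma:=\Gal(L/K)\subset\mu_d,\quad W:=\epsilon H^1(\overline{C}_t,\Z_\ell),\quad P:=eH^2(\overline{S},\Z_\ell(1)).$$
The group $\F_p$ acts trivially on $H^0$ and $H^2$ of the curve. By the K\"unneth formula, $eH^i(\overline S,\Z_\ell)=0$ for $i\neq2$, and $P$ is a direct summand of the Galois module $W\otimes W(1)$. Since $C_1$ is defined over $k$ and $k$ contains the roots of unity, the absolute Galois group of $K$ acts on $W$ and on $P$ through $\Gamma\subset\mu_d$.

\begin{proposition}\label{prop: permutation}
The module $P$ is a direct summand of $\Z_\ell^{a}\oplus\Z_\ell[\Gamma]^{b}$ for some $a$ and $b$.
\end{proposition}
\begin{proof}
Let $\Lambda:=\Z_\ell[\mu_d]$. It suffices to prove that $W\otimes W$, with the diagonal action, is a direct summand of a sum of copies of $\Z_\ell$ and $\Lambda$.

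Let $C^\circ\subset\overline C_t$ be the complement of $\infty$ and of the $p$ points with $x=0$, and put $V:=\epsilon H^1(C^\circ,\Z_\ell)$. The removed points are fixed by $\mu_d$, so the residues give an exact sequence of $\Lambda$-modules
\begin{equation}\label{eq: residues}0\ra W\ra V\ra\Z_\ell^{p-1}\ra0\end{equation}
with trivial action on the last term.

We show that $V$ is projective. The Sylow $\ell$-subgroup $H$ of $\mu_d$ acts freely on $C^\circ$. We have $\epsilon H^i(C^\circ,\F_\ell)=0$ for $i\neq1$, and $\epsilon H^1(C^\circ,\F_\ell)=V/\ell V$. The Hochschild--Serre spectral sequence gives
$$H^1(H,V/\ell V)=\epsilon H^2(C^\circ/H,\F_\ell)=0,$$
because $C^\circ/H$ is an affine curve. Hence $V/\ell V$ is free over $\F_\ell[H]$, by \cite[Chapter IX, Theorem 5]{Se}. As $V$ has no torsion, it is free over $\Z_\ell[H]$, and so it is projective over $\Lambda$.

Let $I\subset\Lambda$ be the augmentation ideal. By \eqref{eq: residues} and Schanuel's lemma, $W\oplus\Lambda^{p-1}\simeq I^{\oplus(p-1)}\oplus V$. The tensor product of a projective module with a lattice is projective, so it remains to consider $I\otimes I$. Since $\mu_d$ is cyclic, there are exact sequences
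$$0\ra\Z_\ell\ra\Lambda\ra I\ra0,\qquad 0\ra I\otimes I\ra\Lambda\otimes I\ra I\ra0,$$
and $\Lambda\otimes I\simeq\Lambda^{d-1}$. By Schanuel's lemma again, $(I\otimes I)\oplus\Lambda\simeq\Z_\ell\oplus\Lambda^{d-1}$.
\end{proof}

\begin{proposition}\label{prop: divisors}
For $K'=K$ and for $K'=L$, the first Chern class maps $e\Pic(S_{K'})_R\otimes\Z_\ell$ onto the invariants of $\Gal(\overline K/K')$ in $P$.
\end{proposition}
\begin{proof}
By Lemmas \ref{lemma: m2} and \ref{lemma: BS}, $m^2P$ is contained in $\gamma_*H^2(\overline D,\Z_\ell(1))$, hence in $\NS(\overline S)\otimes\Z_\ell$. The latter is saturated in $H^2(\overline S,\Z_\ell(1))$, by the Kummer sequence. So $P=e\NS(\overline S)_R\otimes\Z_\ell$. Each factor of $\Pic^0(\overline S)=\Pic^0(\overline C_t)^2$ is fixed by one factor $\F_p$, so $e\NS(\overline S)_R=e\Pic(\overline S)_R$. Taking invariants under a finite group commutes with the flat extension $R\ra\Z_\ell$. Finally, $\Pic(S_{K'})$ is the group of invariants in $\Pic(\overline S)$, because $S$ has a $K$-point.
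\end{proof}

\subsection{The proof of Theorem \ref{theorem: surface}}
The argument is modeled on the study of zero-cycles on rational surfaces in \cite{CT1}. By Lemma \ref{lemma: T} and Proposition \ref{prop: product} we can assume that $K$ is perfect. By Lemma \ref{lemma: m2} it is enough to prove that $e\left(\CH^2(S)[\ell]\right)=0$ for every prime $\ell\neq p$.

Since $\CH^2(S)$ is the motivic cohomology group $H^4(S,\Z(2))$, there is an exact sequence
\begin{equation}\label{eq: bockstein}H^3(S,\Z(2))\ra H^3(S,\Z/\ell(2))\ra\CH^2(S)[\ell]\ra0.\end{equation}
By the Merkurjev--Suslin theorem, the middle group injects into $H^3_{\et}(S,\mu_\ell^{\otimes2})$, see \cite{MS} and \cite{GL}. All these maps commute with $e$, which is a combination of automorphisms. So it suffices to show that $eH^3_{\et}(S,\mu_\ell^{\otimes2})$ is contained in the image of $H^3(S,\Z(2))_R$.

The group $eH^i(\overline S,\mu_\ell^{\otimes2})$ is $P\otimes\mu_\ell$ for $i=2$, and zero otherwise. Hence the Hochschild--Serre spectral sequence gives
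\begin{equation}\label{eq: HS}eH^3_{\et}(S,\mu_\ell^{\otimes2})\simeq H^1(K,P\otimes\mu_\ell).\end{equation}
By Proposition \ref{prop: permutation} there is a split surjection $\Z_\ell^a\oplus\Z_\ell[\Gamma]^b\ra P$. By Shapiro's lemma and Kummer theory, it induces a surjection
$$(K^*/K^{*\ell})^a\oplus(L^*/L^{*\ell})^b\ra H^1(K,P\otimes\mu_\ell).$$
Thus the target is generated by the classes $\operatorname{Cor}_{K'/K}(u\cup\xi)$, where $K'\in\{K,L\}$, $u\in K'^*$, and $\xi\in P$ is fixed by $\Gal(\overline K/K')$. By Proposition \ref{prop: divisors} we can assume that $\xi=c_1(\mathcal{D})$ with $\mathcal{D}\in e\Pic(S_{K'})_R$. The product of $u\in H^1(S_{K'},\Z(1))$ and $\mathcal{D}\in H^2(S_{K'},\Z(1))_R$ lies in $H^3(S_{K'},\Z(2))_R$. Its pushforward to $S$ corresponds, under \eqref{eq: HS}, to $\pm\operatorname{Cor}_{K'/K}(u\cup\xi)$. This proves the theorem. \qed

\section{The fourfold $C_t^4$ and the Fermat hypersurfaces}\label{sec: fourfold}

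We now square the surface of the previous section. The outcome is the following theorem, which holds without any assumption on the index.

\begin{theorem}\label{theorem: power of p}
Let $n\geq3$, and let $X\subset\PP^n_k$ be a smooth hypersurface with equation \eqref{eq: X}. Then $\Tor(X)$ is a power of $p$.
\end{theorem}

We write $\Phi:=x_0^d+x_1^d+x_2^d+x_3^d$.

\begin{proposition}\label{prop: fourfold}
For every $K$, all $t,c\in K$ and $j\leq1$, we have $T_j(\A^4_K,t\Phi+c)=0$.
\end{proposition}
\begin{proof}
By Lemma \ref{lemma: T} we can adjoin a root of $z^p-z=c$ and pass to the perfect closure. So we assume that $c=0$ and that $K$ is perfect. If $t=0$, the cover is a disjoint union of copies of $\A^4$ and the statement is clear.

Let $t\neq0$. By Theorem \ref{theorem: surface} over the field $K(S)$, Lemma \ref{lemma: BS} applies with $N=1$. So the action of $e_2\times e_2$ on $\CH_j(S\times S)_R$ factors through
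$$(\iota\times\iota)^*:\CH_j(S\times S)_R\ra\CH_{j-2}(D\times D)_R,$$
and the target is zero for $j\leq1$. By \eqref{eq: e4}, $e_4\CH_j(C_t^4)_R=0$. We conclude by Proposition \ref{prop: product}.
\end{proof}

\begin{corollary}\label{cor: affine}
Let $g'\in K[w_1,\dots,w_s]$ be any polynomial, $s\geq 0$, and let $Y\subset\A^{4+s}_K$ be the hypersurface $\Phi+g'=0$. Then $\CH_0(Y)_R=0$.
\end{corollary}
\begin{proof}
Consider the projection of $\A^{4+s}\times\A^1$ to the coordinates $(w,t)$. On each fiber, the function $t(\Phi+g')$ is as in Proposition \ref{prop: fourfold}. So $T_1(\A^{4+s}\times\A^1,t(\Phi+g'))=0$ by Lemma \ref{lemma: T}(3), and Proposition \ref{prop: exponential} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: power of p}]
For $3\leq s\leq n$ put $X_s:=X\cap\{x_{s+1}=\dots=x_n=0\}$. If $s>3$, then $X_s\setminus X_{s-1}$ is an affine hypersurface as in Corollary \ref{cor: affine}. By localization, $\CH_0((X_3)_K)_R\ra\CH_0(X_K)_R$ is surjective for every $K$. It remains to treat the Fermat surface $X_3=F_3$.

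This surface is unirational \cite{Sh,SK}. Indeed, by \eqref{eq: hermitian} it is dominated by the surface $u^qv+uv^q+w^q+w=0$. After putting $v=y^q$ and $a=yu+w$, this equation reads $a^q+a+(y^{q^2}-y)u=0$, which is linear in $u$. So $\Tor(F_3)$ is finite. The N\'eron--Severi group of a smooth surface in $\PP^3$ has no torsion, so $\Tor(F_3)$ is a power of $p$ by (T3).
\end{proof}

\begin{corollary}\label{cor: main}
Statements (1) and (2) of the Main Theorem hold.
\end{corollary}
\begin{proof}
Let $n\geq d$. Then $\Tor(F_n)$ is a power of $p$ by Theorem \ref{theorem: power of p}, and it divides a power of $d$ by Proposition \ref{prop: power of d}. Since $p\nmid d$, it is 1. If $n<d$, then $H^{n-1}(F_n,\OO)\neq0$, so $\Tor(F_n)\neq1$ by (T1). Statement (2) follows from Theorem \ref{theorem: power of p} and (T2).
\end{proof}

By Dirichlet's theorem, for each $d$ there are infinitely many primes $p$ to which this applies.

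\section{The quotients of products of Fermat hypersurfaces}\label{sec: quotients}

Let $X=F_{n_1}\times\dots\times F_{n_s}$, with $n_i\geq2$. Let $H$ be a group acting on $X$ by multiplying the coordinates by $d$-th roots of unity, and let $X_H$ be a smooth projective model of $X/H$. Fiammengo and L\"uders conjecture that $\Tor(X_H)$ divides a power of $d$ exactly when $H^i(X_H,\OO)=0$ for all $i>0$, see \cite[Conjecture 1.8]{FL}. Their motivation is the complex case, which we do not address. We prove the statement when $p\equiv-1\bmod d$, and we assume this congruence throughout the section.

\begin{theorem}\label{theorem: quotients}
The torsion order $\Tor(X_H)$ divides a power of $d$ if and only if $H^i(X_H,\OO)=0$ for all $i>0$. If $H^1(X_H,\OO)=0$, then $\Tor(X_H)$ divides $pd^a$ for some $a$.
\end{theorem}

Let $B$ be the Fermat curve with affine equation $u^d+v^d=1$, and let $J$ be its Jacobian.

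\begin{lemma}\label{lemma: superspecial}
The Jacobian $J$ is isomorphic to a power of a supersingular elliptic curve $E$.
\end{lemma}
\begin{proof}
The forms $u^{a-1}v^{b-d}du$, with $a,b\geq1$ and $a+b<d$, are a basis of $H^0(B,\Omega^1)$. So a character $\chi$ of $\mu_d^2$ and its inverse never both occur in $H^1(B,\OO)$. The Frobenius maps the $\chi$-eigenspace to the eigenspace of $\chi^p=\chi^{-1}$, hence it is zero on $H^1(B,\OO)=H^1(J,\OO)$. By a theorem of Oort \cite{O}, an abelian variety with this property is a power of a supersingular elliptic curve.
\end{proof}

The ring $\mathcal{E}:=\operatorname{End}(E)$ is a maximal order in the quaternion algebra ramified at $p$ and $\infty$. Its largest commutative quotient is $\F_{p^2}$, as one checks locally at each prime. The action on $\Lie E$ embeds this quotient in $k$. For a field $L\supset k$ we identify $E(L)$ with $A_0(E_L)$, and $J(L)$ with $A_0(B_L)$.

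\begin{proposition}\label{prop: symbols}
Let $G$ be a group of order prime to $p$, acting on $B^r$ through a homomorphism to $(\mu_d^2)^r$. Let $\Sigma$ be the image of the exterior product $J(L)^{\otimes r}\ra\CH_0(B^r_L)$.
\begin{enumerate}
\item If $r\geq2$, then $p\Sigma=0$.
\item If $r\geq 1$ and $\left(H^1(B,\OO)^{\otimes r}\right)^G=0$, then $N_G\Sigma=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $r=1$, then $N_G(J)$ is an abelian subvariety fixed pointwise by $G$. Its Lie algebra is contained in $H^1(B,\OO)^G$, and (2) follows.

Let $r\geq2$. For $a,b\in E(L)$ let $\{a,b\}\in\CH_0(E^2_L)$ be their exterior product. Let $\phi\in\mathcal{E}$. We push forward the relation $[a+b]-[a]-[b]+[0]=0$ along the maps $(\mathrm{id},\phi)$, $(\mathrm{id},0)$ and $(0,\phi)$ from $E$ to $E^2$. This shows that $a\mapsto\{a,\phi a\}$ is additive, that is,
$$\{a,\phi b\}+\{b,\phi a\}=0.$$
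For $\phi=\mathrm{id}$ this says that the product is antisymmetric. Therefore $\{a,\phi b\}=\{\phi a,b\}$.

Let $\mathcal{K}$ be the image of $E(L)^{\otimes r}$ in $\CH_0(E^r_L)$. It carries $r$ commuting actions of $\mathcal{E}$, one for each factor, and we have just seen that they coincide. So they all factor through the same action of $\F_{p^2}$.

Put $M:=\operatorname{Hom}(E,J)$ and $M':=M\otimes_{\mathcal{E}}\F_{p^2}$. By Lemma \ref{lemma: superspecial} there are $\mu_d^2$-equivariant isomorphisms
$$J(L)\simeq M\otimes_{\mathcal{E}}E(L),\qquad M'\otimes_{\F_{p^2}}k\simeq\Lie J\simeq H^1(B,\OO).$$
Each element of $M$ is induced by a correspondence between the curves $E$ and $B$. Hence the surjection $J(L)^{\otimes r}\ra\Sigma$ factors equivariantly through
$$M^{\otimes r}\otimes_{\mathcal{E}^{\otimes r}}\mathcal{K}\simeq(M')^{\otimes r}\otimes\mathcal{K},$$
where the tensor products on the right are over $\F_{p^2}$, and $G$ acts only on $(M')^{\otimes r}$. This group is killed by $p$. Under the assumption of (2), $(M')^{\otimes r}$ has no nonzero invariants, so it is killed by $N_G$.
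\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: quotients}]
The ``only if'' part is (T1). For the rest we use the inductive structure of Shioda and Katsura \cite{SK}. Write $F_n$ in affine coordinates as $x_1^d+\dots+x_n^d=1$. The formula
$$(x_1,\dots,x_n)=(u_1,\ v_1u_2,\ \dots,\ v_1\cdots v_{n-2}u_{n-1},\ v_1\cdots v_{n-1})$$
defines a dominant rational map $B^{n-1}\dashrightarrow F_n$, and $k(x_1^d,\dots,x_n^d)=k(u_1^d,\dots,u_{n-1}^d)$. So, with $r=\dim X$, the field $k(X_H)$ lies between $k(B^r)$ and its subfield of $(\mu_d^2)^r$-invariants. Hence $k(X_H)=k(B^r)^G$ for a subgroup $G\subset(\mu_d^2)^r$. By \cite{CR}, the cohomology of the structure sheaf is a birational invariant of quotients of smooth projective varieties by groups of order prime to $p$. Thus
\begin{equation}\label{eq: kunneth}H^i(X_H,\OO)\simeq H^i(B^r,\OO)^G\simeq\bigoplus_{I\subset\{1,\dots,r\},\ |I|=i}\left(H^1(B,\OO)^{\otimes I}\right)^G.\end{equation}

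Let $\eta\in\CH_0(B)[1/d]$ be the hyperplane class divided by $d$. It is invariant under $\mu_d^2$, and $\CH_0(B_L)[1/d]=\Z[1/d]\eta\oplus J(L)[1/d]$. Every closed point of $B^r_K$ is the pushforward of a product of rational points over its residue field. So $A_0(B^r_K)[1/d]$ is generated by pushforwards, from finite extensions $L/K$, of products $z_1\times\dots\times z_r$, where $z_i\in J(L)$ for $i$ in a nonempty set $I$ and $z_i=\eta$ otherwise.

We apply Proposition \ref{prop: symbols} to the action of $G$ on $B^I$. If all the groups \eqref{eq: kunneth} with $i>0$ vanish, then $N_G$ kills $A_0(B^r_K)[1/d]$. If the group with $i=1$ vanishes, then $pN_G$ kills it. By Lemma \ref{lemma: quotient} we have $\pi_*N_G\pi^*=|G|^2$. So $A_0((X_H)_K)[1/d]$ is zero in the first case, and is killed by $p$ in the second.
\end{proof}

\begin{corollary}
If $3\leq n<d$, then $\Tor(F_n)=p$.
\end{corollary}
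\begin{proof}
It is a power of $p$ different from 1, by Corollary \ref{cor: main}. Since $H^1(F_n,\OO)=0$, it divides $pd^a$ for some $a$.
\end{proof}

\section{The quartics of dimension at least four}\label{sec: quartics}

In this section $k$ is any algebraically closed field of characteristic different from 2 and 3. The binary quartic $y(y^3+z^3)$ has a symmetry of order 3, besides the 2-group of symmetries which every nonsingular binary quartic has. This gives two coprime bounds for the torsion order, and proves the last assertion of the Main Theorem.

\begin{theorem}
Let $n\geq5$, and let $g(w)$ be a nonsingular quartic form in $n-5$ variables, with $g=0$ if $n=5$. The quartic $X\subset\PP^n$ with equation
$$\sum_{j=1}^3y_j(y_j^3+z_j^3)+g(w)=0$$
is smooth and has a decomposition of the diagonal.
\end{theorem}
\begin{proof}
The equation is a sum of nonsingular forms in disjoint sets of variables, so $X$ is smooth. We prove that $A_0(X_K)\otimes\Z_{(\ell)}=0$ for every prime $\ell$, by Lemma \ref{lemma: IM}.

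{\bf If $\ell=2$}, let $G=\mu_3^3$ act on $z_1,z_2,z_3$. For every character $(a_1,a_2,a_3)\in(\Z/3\Z)^3$ there is a nonempty set $I$ with $\sum_{j\in I}a_j=0$. The character is trivial on the subgroup $\mu_3$ which scales the $z_j$, $j\in I$. The quotient by this subgroup is rational, by Lemma \ref{lemma: rational} in the chart $y_1=1$.

{\bf If $\ell$ is odd}, we use that four distinct points of $\PP^1$ can be moved to $\pm\rho,\pm\rho^{-1}$ for some $\rho$. So there are linear coordinates and a constant $\lambda$ such that
$$y_j(y_j^3+z_j^3)=u_j^4+\lambda u_j^2v_j^2+v_j^4.$$
With $i^2=-1$, this form is preserved by
$$\alpha_j:(u_j,v_j)\mapsto(iu_j,iv_j),\quad \beta_j:(u_j,v_j)\mapsto(-u_j,v_j),\quad\sigma_j:(u_j,v_j)\mapsto(v_j,u_j).$$
Let $G$ be the 2-group generated by these nine linear maps. The $\alpha_j$ are central, and $\sigma_j\beta_j\sigma_j=\alpha_j^2\beta_j$. On an irreducible representation each $\alpha_j$ is a scalar, and $\alpha_j^2=\pm1$. Two of these three signs agree, say those for $j=1,2$.

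If $\alpha_1^2=\alpha_2^2=1$, then one of $\alpha_1$, $\alpha_2$ and $\alpha_1\alpha_2$ acts trivially on the representation. It generates a group $\mu_4$, and the quotient of $X$ by this group is rational, by Lemma \ref{lemma: rational} in the chart $v_3=1$.

If $\alpha_1^2=\alpha_2^2=-1$, choose a common eigenvector of $\beta_1$ and $\beta_2$. For $j=1,2$, applying $\sigma_j$ changes the sign of its eigenvalue for $\beta_j$ and preserves the other eigenvalue. So there is a nonzero vector fixed by $H=\langle\beta_1,\beta_2\rangle$, a group which acts faithfully on $X$. In the chart $v_3=1$, with $s_j=u_j^2$, the quotient $X/H$ has equation
$$s_1^2+s_2^2+\lambda(v_1^2s_1+v_2^2s_2)+c(v_1,v_2,u_3,w)=0$$
for a polynomial $c$. In the coordinates $s_1+is_2$ and $s_1-is_2$ this equation has degree one in each of them. Hence $X/H$ is rational.
\end{proof}

\begin{thebibliography}{BBPZ}

\bibitem[B1]{B1} S. Bloch, {\it Algebraic cycles and higher $K$-theory}, Adv. Math. 61 (1986).

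\bibitem[B2]{B2} S. Bloch, {\it The moving lemma for higher Chow groups}, J. Algebraic Geom. 3 (1994).

\bibitem[BS]{BS} S. Bloch, V. Srinivas, {\it Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).

\bibitem[BBPZ]{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka, Z. Zhang, {\it Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[CL]{CL} A. Chatzistamatiou, M. Levine, {\it Torsion orders of complete intersections}, Algebra Number Theory 11 (2017).

\bibitem[CR]{CR} A. Chatzistamatiou, K. R\"ulling, {\it Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory 5 (2011).

\bibitem[CT1]{CT1} J.-L. Colliot-Th\'el\`ene, {\it Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces}, Invent. Math. 71 (1983).

\bibitem[CT2]{CT2} J.-L. Colliot-Th\'el\`ene, {\it $CH_0$-trivialit\'e universelle d'hypersurfaces cubiques presque diagonales}, Algebr. Geom. 4 (2017).

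\bibitem[FL]{FL} E. Fiammengo, M. L\"uders, {\it Stably $\A^1$-connected varieties that are not $\A^1$-connected}, arXiv:2612.25123.

\bibitem[GL]{GL} T. Geisser, M. Levine, {\it The Bloch--Kato conjecture and a theorem of Suslin--Voevodsky}, J. Reine Angew. Math. 530 (2001).

\bibitem[H]{H} J. Hotchkiss, {\it The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[IM]{IM} H. Inose, M. Mizukami, {\it Rational equivalence of $0$-cycles on some surfaces of general type with $p_g=0$}, Math. Ann. 244 (1979).

\bibitem[K]{K} B. Kahn, {\it Torsion order of smooth projective surfaces}, with an appendix by J.-L. Colliot-Th\'el\`ene, Comment. Math. Helv. 92 (2017).

\bibitem[MS]{MS} A. S. Merkurjev, A. A. Suslin, {\it $K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

\bibitem[O]{O} F. Oort, {\it Which abelian surfaces are products of elliptic curves?}, Math. Ann. 214 (1975).

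\bibitem[OY]{OY} N. Otsubo, T. Yamazaki, {\it Motivic Gauss and Jacobi sums}, preprint (2024).

\bibitem[Se]{Se} J.-P. Serre, {\it Local fields}, Graduate Texts in Mathematics 67, Springer, 1979.

\bibitem[Sh]{Sh} T. Shioda, {\it An example of unirational surfaces in characteristic $p$}, Math. Ann. 211 (1974).

\bibitem[SK]{SK} T. Shioda, T. Katsura, {\it On Fermat varieties}, T\^ohoku Math. J. 31 (1979).

\bibitem[T]{T} B. Totaro, {\it Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. 29 (2016).

\bibitem[V]{V} C. Voisin, {\it On the universal $\CH_0$ group of cubic hypersurfaces}, J. Eur. Math. Soc. 19 (2017).

\end{thebibliography}

\end{document}
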